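\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\p{{\mathbb P}}
\def\e{{\mathbb E}}
\def\q{{\mathbb Q}}
\def\z{{\mathbb Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Var}{Var}

\title{Sharp downward deviations for the maximum local time\\ of planar simple random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that simple random walk on $\z^2$, in discrete or continuous time, keeps all its local times at most $k$ up to time $t$ with probability $\exp\{-(\lambda+o(1))t/t_k\}$, where $t_k=\sqrt{\pi k}\,e^{\sqrt{\pi k}}$. This holds whenever $k\to\infty$ and $t/t_k\to\infty$, so it covers all moderate and large downward deviations. The constant $\lambda$ is the free energy of Brownian motion penalized by its critical multiplicative chaos. We deduce the almost sure lower envelope of the Erd\H os--Taylor maximum, including the constant term.
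\end{abstract}

\section{Introduction}

Erd\H os and Taylor \cite{ET} conjectured that in $n$ steps a planar simple random walk visits its favourite site about $\pi^{-1}(\log n)^2$ times. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved this. At the next order, Rosen \cite{Rosen} obtained tightness for the Brownian analogue and asked for the same result for the walk. Jego \cite{Jego} constructed the critical Brownian multiplicative chaos and conjectured that it governs the limit law. Limit laws are known for the favourite point on a regular tree \cite{BLtree} and for planar cover times \cite{DRZ,LS,Zhou}.

Much less is known about the lower tail. For $d\ge3$, Li and Zheng \cite{LZ,LZ2} found its sharp exponential rate. There a large local time is produced by a short stretch of the path, and the rate is that of a Poisson process of such stretches. In the plane, Collin and Popov \cite{CP} studied deviation exponents for the local times of independent excursions. The Poisson picture does not apply to the planar walk. A thick site is built on all time scales, up to the scale on which thick sites first appear. The present paper determines the sharp rate in this setting.

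Let $(S_n)$ be simple random walk on $\z^2$ started at $0$, and let $(Y_t)$ be the same walk with independent $\mathrm{Exp}(1)$ holding times. Their local times are
\[
\xi(t,x):=\sum_{0\le i\le t}\mathbf 1\{S_i=x\},\qquad \ell(t,x):=\int_0^t\mathbf 1\{Y_s=x\}\,ds .
\]
We treat both walks together. The pair $(X,L)$ denotes either $(S_{\lfloor\cdot\rfloor},\xi)$ or $(Y,\ell)$, and constants may depend on this choice. For real $k>0$, set
\[
L^*(t):=\max_xL(t,x),\qquad t_k:=\sqrt{\pi k}\;e^{\sqrt{\pi k}} .
\]

\subsection{Main results}

\begin{theorem}[Downward deviations]\label{thm:down}
There is $\lambda\in(0,\infty)$ such that, as $k\to\infty$ and $t/t_k\to\infty$,
\[
\p\bigl(L^*(t)\le k\bigr)=\exp\{-(\lambda+o(1))\,t/t_k\}.
\]
In particular, for every $\beta\in(0,1)$,
\[
\p\Bigl(L^*(t)\le\frac\beta\pi(\log t)^2\Bigr)=\exp\Bigl\{-(\lambda+o(1))\frac{t^{1-\sqrt\beta}}{\sqrt\beta\,\log t}\Bigr\}.
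\]
\end{theorem}

\begin{corollary}[Lower envelope]\label{cor:lil}
Almost surely,
\[
\liminf_{t\to\infty}\Bigl(\sqrt{\pi L^*(t)}-\log t+\log\log t+\log\log\log t\Bigr)=\log\lambda .
\]
\end{corollary}

The constant is determined by the window $t\asymp t_k$. Let $B$ be standard planar Brownian motion. Let $M_s$ be the total mass of the critical chaos of $B[0,s]$, defined in Section~\ref{sec:exit}. Write $X^{(k)}_s:=X_{st_k}/\sqrt{t_k/2}$, linearly interpolated.

\begin{theorem}[Critical window]\label{thm:window}
There is $c_*\in(0,\infty)$ such that, for every $s>0$ and every bounded continuous functional $\Phi$ of paths on $[0,s]$,
\[
\lim_{k\to\infty}\e\bigl[\Phi(X^{(k)});\,L^*(st_k)\le k\bigr]=\e\bigl[\Phi(B)e^{-c_*M_s}\bigr].
\]
Moreover, $M_s$ has the law of $s^2M_1$, and $0<M_1<\infty$ almost surely.
\end{theorem}

The proof of Theorem~\ref{thm:down} shows that
\begin{equation}\label{eq:lambda}
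\lambda=-\lim_{s\to\infty}\frac1s\log F(s),\qquad F(s):=\e\,e^{-c_*s^2M_1}.
\end{equation}
We do not have a closed form for $\lambda$.

\begin{remark}[Gumbel fluctuations]
Theorem~\ref{thm:window} gives $\p(\sqrt{\pi L^*(t)}\le\log t-\log\log t+y)\to F(e^{-y})$. This is the fixed-time form of the limit law conjectured in \cite{Jego}. A limit law alone does not give Theorem~\ref{thm:down}, which requires exchanging the limits $k\to\infty$ and $s\to\infty$.
\end{remark}

\begin{remark}[Walks with bounded multiplicity]
Let $\mu_k$ be the exponential growth rate of the number of lattice paths visiting no site more than $k$ times, so that $\mu_1$ is the connective constant of $\z^2$. Theorem~\ref{thm:down} in discrete time gives $4-\mu_k\sim4\lambda/t_k$.
\end{remark}

Let us describe the proofs. The upper bound in Theorem~\ref{thm:down} follows by cutting the path into blocks. For the lower bound, optimal blocks must be joined at subexponential cost, uniformly in $k$. We use the Hammersley--Welsh decomposition into bridges \cite{HW}. Joining lattice bridges directly overcounts by a factor that diverges with $k$. We therefore join them at a coarser resolution, which depends on their duration, and let them overlap slightly. An analogous exchange of limits for one-dimensional polymers appears in \cite{HHK}.

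For Theorem~\ref{thm:window}, we compute the conditional probability that a site is a high local maximum. An isomorphism theorem reduces this to a ballot problem for the pinned free field, of the kind studied by Biskup and Louidor \cite{BL}. The answer is a multiple of the density that defines Jego's measure.

Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:down} derives Theorem~\ref{thm:down} and Corollary~\ref{cor:lil} from Theorem~\ref{thm:window}, which is proved in Section~\ref{sec:window}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Potential theory and ballot estimates}

Write $B(x,\rho)$ for the set of sites within distance $\rho$ of $x$, $B(\rho):=B(0,\rho)$, and $\partial V$ for the outer boundary of $V$. Let $G_V$ be the Green function of $V$ and $\hm_V$ its harmonic measure from infinity. Let $A$ be $\pi/2$ times the potential kernel, so that $A(y)=\log|y|+\kappa+O(|y|^{-2})$.

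\begin{lemma}[Chapters 4 and 6 of \cite{LL}]\label{lem:pot}
Let $1\le r\le R/4$.
\begin{enumerate}
\item For $y,y'\in B(r)$, $\frac\pi2G_{B(R)}(y,y')=\log R+\kappa-A(y-y')+O(r/R)$.
\item From $r\le|y|\le R$, the walk hits $B(r)$ before $\partial B(R)$ with probability $\frac{\log(R/|y|)}{\log(R/r)}+O(1/r)$.
\item From $|v|\ge4r$, it first enters $B(r)$ at $y$ with probability $\hm_{B(r)}(y)\bigl(1+O(r\log|v|/|v|)\bigr)$.
\item For finite $V$, the sum $\sum_x\hm_V(x)A(x-y)$ does not depend on $y\in V$.
\end{enumerate}
\end{lemma}

For simple random walk $Z$ on $\z$ started at $0$, and $a\ge1$, we use the classical bounds
\begin{gather}
\p(Z[0,I]\subset[0,a])\le\frac{Ce^{-cI/a^2}}{\sqrt{I+1}},\qquad
\p(Z[0,I]\subset[0,\infty),\,Z_I\le2)\le\frac C{(I+1)^{3/2}},\label{eq:1d}\\
\p(Z[0,I]\subset[0,Z_I+a])=\p(Z[0,I]\subset[-a,Z_I])\le\frac{Ca}{I+1}.\label{eq:1dbridge}
\end{gather}
The last follows by applying the ballot estimate to each half of the path.

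\subsection{The free field}

The free field on a finite set $V$ is the centred Gaussian field with covariance $\frac\pi2G_V$.

\begin{lemma}[\cite{BZ,Ding}]\label{lem:max}
The maximum $M$ of the free field on a square of side $e^j$ satisfies $\e M=2j+O(\log j)$, and $\p(M\le\e M-a)\le C\exp(-ce^{ca})$ for $0\le a\le cj^{2/3}$.
\end{lemma}

Let $f\ge0$ on $\partial V$, extended harmonically to $V$. Consider lattice paths $\gamma$ with both endpoints in $\partial V$ and all other vertices, at least one, in $V$. Let $\mathcal P$ be a Poisson process of such paths with intensity
\begin{equation}\label{eq:intensity}
\pi^{-1}f(\gamma_{\rm start})f(\gamma_{\rm end})4^{-|\gamma|}.
\end{equation}
Give them $\mathrm{Exp}(1)$ holding times, and let $\ell$ be their total local time in $V$. Let $\mathcal L$ be an independent loop soup in $V$ of intensity $1/2$. Its occupation field is $\phi^2/\pi$, where $\phi$ is a free field \cite{LeJan}.

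\begin{lemma}[Isomorphism; see \cite{ALS,EKMRS,LeJan,Werner}]\label{lem:iso}
One can couple $(\mathcal P,\mathcal L)$ with a field $\psi$ distributed as $\phi+f$ so that $\psi^2=\pi\ell+\phi^2$ on $V$. Given $\psi$, the numbers $K_e$ of traversals of the edges $e=\{y,y'\}$ by $\mathcal P\cup\mathcal L$ are independent Poisson variables with means $|\psi(y)\psi(y')|/(2\pi)$, conditioned on $\sum_{e\ni y}K_e$ being even for all $y\in V$.
\end{lemma}

Both claims follow from the random walk expansion of Gaussian integrals. For $x_e\in[0,1]$ and $v_y\ge0$, it gives
\[
\e\Bigl[\prod_ex_e^{K_e}\,e^{-\sum_yv_y(\pi\ell+\phi^2)(y)}\Bigr]
=\e\exp\Bigl\{-\sum_yv_y\psi(y)^2+\sum_e(x_e-1)\frac{\psi(y)\psi(y')}{2\pi}\Bigr\},
\]
and one then sums over the signs of $\psi$.

\subsection{Critical Brownian multiplicative chaos}

Let $D$ be a disc centred at $0$, and stop $B$ on leaving $D$. Let $L_{v,\eps}$ be the occupation density of $|B-v|$ at $\eps$. Put
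\begin{equation}\label{eq:chaos}
H_v:=\sqrt{L_{v,\eps}/\eps},\qquad g(H):=\sqrt{|\log\eps|}\,\eps^2\bigl(2|\log\eps|-H\bigr)e^{2H},\qquad\mu_\eps(dv):=g(H_v)\,dv .
\end{equation}

\begin{proposition}[Theorem 1.1 and Proposition 1.1 in \cite{Jego}]\label{prop:jego}
As $\eps\to0$, $\mu_\eps$ converges weakly in probability to a positive nonatomic measure $\mu$ with $0<\mu(D)<\infty$ almost surely. Also, $\sqrt{|\log\eps|}\,\eps^2\int_De^{2H_v}dv\to0$ in probability.
\end{proposition}

\section{Proof of Theorem \ref{thm:down}}\label{sec:down}

In this section we assume Theorem~\ref{thm:window}. A path is \emph{good} if all its local times are at most $k$. Put $P_k(t):=\p(L^*(t)\le k)$. Subpaths of good paths are good, so $P_k$ is submultiplicative on the integers. Hence
\[
\lambda_k:=-\lim_{t\to\infty}t^{-1}\log P_k(t)\quad\text{exists, and}\quad P_k(t)\ge e^{-\lambda_k\lceil t\rceil}.
\]
The continuous function $F(s)=\lim_kP_k(st_k)$ is also submultiplicative, so \eqref{eq:lambda} defines $\lambda\in(0,\infty]$.

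\subsection{Upper bound and two preliminary estimates}

Use $P_k(t)\le P_k(\lfloor st_k\rfloor)^{\lfloor t/(st_k)\rfloor}$, and let $s\to\infty$ after $k\to\infty$. This gives the upper bound in Theorem~\ref{thm:down}. It also gives $\lambda\le\liminf_k\lambda_kt_k$, which is finite by the next lemma.

We will twice use the following fact. If $v_0=1$, $v_1=W>0$ and $v_{q+1}\ge Wv_q-\eta v_{q-1}$ with $\eta\ge0$, then by induction
\begin{equation}\label{eq:rec}
\eta\le W^2/4\quad\Longrightarrow\quad v_q\ge(W/2)v_{q-1}\ge(W/2)^q .
\end{equation}

\begin{lemma}\label{lem:rough}
For large $k$, we have $1-P_k(t)\le Ct/t_k$ for all $t\ge1$, and $\lambda_kt_k\le C$.
\end{lemma}

\begin{proof}
Choose $s$ with $F(s)>1/2$. For large $k$, $P_k(\lceil t\rceil)^{\lfloor st_k/\lceil t\rceil\rfloor}\ge1/2$, which gives the first claim.

For the second, we force a drift, as is done for the range in \cite{PV}. Call the second coordinate the height, and cut the path into blocks of duration $t=\lfloor\delta t_k\rfloor$. Require each block to rise by at least $\sqrt t$, and to go at most $\sqrt t/4$ below its start or above its end. This has probability $W\ge c$ for large $k$, with $c$ independent of $\delta$. Nonadjacent blocks are then disjoint.

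Let $v_q$ be the probability that the first $q$ blocks behave in this way and that any two consecutive ones form a good path. For small $\delta$, \eqref{eq:rec} applies with $\eta=1-P_k(2t)\le C\delta$. Thus $P_k(qt)\ge(c/2)^q$ for $q\ge2$.
\end{proof}

\subsection{Lower bound}

It remains to prove
\begin{equation}\label{eq:goal}
\limsup_{k\to\infty}\lambda_kt_k\le\lambda .
\end{equation}

\subsubsection{Reduction to bridges}

For an integer $d\ge1$, set $\tau_0^d=0$. Let $\tau^d_{i+1}$ be the first time after $\tau_i^d$ at which the height has changed by $d$, and let $dZ_i^d$ be the height at $\tau_i^d$. Then $Z^d$ is a simple random walk. Uniformly in $d$, the variable $\tau_1^d/d^2$ has an exponential moment and satisfies $\e e^{-\tau_1^d/d^2}\le1-c$.

The path $X[0,\tau_I^d]$, $I\ge1$, is a \emph{$d$-bridge} with $I$ steps if $0\le Z^d_i\le Z^d_I$ for all $i\le I$. Its \emph{span} is $dZ_I^d$. The \emph{weight} of a family $\mathcal B$ of paths is $\sum_I\p(X[0,\tau_I^d]\in\mathcal B)$. By the strong Markov property, weights multiply under concatenation, when paths are counted with their number of decompositions.

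Let $W_k(s)$ be the weight of the good $1$-bridges with duration in $[st_k,(s+1)t_k]$.

\begin{proposition}\label{prop:bridge}
There is $s_0$ such that, for each integer $s\ge s_0$ and all large $k$,
\[
W_k(s)\le s^7e^{-\lambda_kt_ks}.
\]
\end{proposition}

\begin{proof}[Proof of \eqref{eq:goal} assuming Proposition \ref{prop:bridge}]
Take $0<\theta<\theta'<\limsup_k\lambda_kt_k$, and work along a sequence with $\lambda_kt_k\ge\theta'$. Constants here may depend on $\theta,\theta'$, but not on the fixed integer $s$. Put
\[
\Sigma:=\sum_{I\ge0}\e\bigl[e^{\theta\tau_I^1/t_k};\ \tau_I^1\le st_k,\ X[0,\tau_I^1]\text{ is good}\bigr].
\]
With probability tending to one, at least $t_k/4$ of the times $\tau_I^1$ lie in $[(s-1)t_k,st_k]$. Hence
\begin{equation}\label{eq:sigmalow}
\Sigma\ge\tfrac14t_ke^{\theta(s-1)}\bigl(F(s)-o(1)\bigr).
\end{equation}

We now decompose as in \cite{HW}. Cut $Z^1[0,I]$ at its last minimum. Going forward, cut at the last maximum of the remaining part, then at the last minimum of what remains, and so on. Going backward, do the same with first maxima and minima. On each side, stop once the remaining part has range at most $\rho\sqrt{t_k}$. The pieces cut off are good $1$-bridges or their reflections. On each side, their spans decrease strictly from the second piece on.

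The times $\tau^1_i$ are independent of $Z^1$. For small $\rho=\rho(\theta)$, \eqref{eq:1d} shows that each of the two remaining parts contributes a factor at most
\[
C\sum_{I\ge0}(I+1)^{-1/2}\exp\{(C\theta-c\rho^{-2})I/t_k\}\le C\sqrt{t_k}.
\]
Let $\Sigma'$ be the total weight of good $1$-bridges with span above $\rho\sqrt{t_k}$ and duration at most $st_k$, each multiplied by $e^{\theta\,\mathrm{duration}/t_k}$. Summing over sets of distinct spans gives
\[
\Sigma\le Ct_k(1+\Sigma')^2e^{2\Sigma'}.
\]

The walk reaches height $\rho\sqrt{t_k}$ before $-1$ with probability at most $C/\sqrt{t_k}$. In a further time $s_0t_k$, the expected number of weak records of $Z^1$ is at most $C\sqrt{t_k}$. So bridges of duration at most $s_0t_k$ contribute at most $C$ to $\Sigma'$. By Proposition~\ref{prop:bridge}, for large $k$,
\[
\Sigma'\le C+\sum_{i=s_0}^si^7e^{\theta(i+1)-\theta'i}\le C.
\]
With \eqref{eq:sigmalow}, this gives $F(s)\le Ce^{-\theta s}$ for all integers $s\ge1$. Thus $\lambda\ge\theta$.
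\end{proof}

\subsubsection{Proof of Proposition \ref{prop:bridge}}

Take $s$ large and then $k$ large. Set
\[
\delta:=e^{-s^2},\qquad d:=\lfloor\delta\sqrt{t_k}\rfloor,\qquad K:=\lceil\delta^{-1/4}\rceil,\qquad\bar I:=\lceil\delta^{-3}\rceil .
\]
By \eqref{eq:1dbridge}, $d$-bridges with at most $\bar I$ steps have weight at most $Cs^2$. Those with more steps and duration at most $(s+1)t_k$ have weight at most $\sum_{I>\bar I}e^{(s+1)t_k/d^2}(1-c)^I\le\delta$.

\smallskip\noindent\textbf{Step 1: Changing the resolution.}
Cut a $1$-bridge when it first reaches height $d-1$. Run the times $\tau^d$ from that point, and cut again at the last of them. The middle part is a $d$-bridge or is empty, because the original path avoids height $-1$ and ends at its maximum.

The first part has weight $1/d$, by gambler's ruin. The last part stays within heights $(-d,d)$ of its start and ends at a weak record. Each level carries at most two weak records in expectation, so its weight is at most $2d$. If the first or last part lasts longer than $t_k/2$, the corresponding bound gains a factor $Ce^{-c/\delta^2}$. Bridges that never reach $d-1$ and last longer than $t_k$ likewise have weight at most $Ce^{-c/\delta^2}$.

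Call a $d$-bridge with $I$ steps \emph{clean} if $2K\le I\le\bar I$ and
\[
Z_i^d\ge3\quad\text{for }i\ge K,\qquad Z_i^d\le Z_I^d-3\quad\text{for }i\le I-K .
\]
Splitting at an offending index and using \eqref{eq:1d}--\eqref{eq:1dbridge}, the displayed conditions exclude weight at most $CK^{-1/2}s^2$. Bridges with $I<2K$ and duration at least $t_k$ have weight at most $\delta$. Let $\mathcal B$ be the family of good clean $d$-bridges with duration at least $(s-1)t_k$, and let $W$ be its weight. We have shown that
\begin{equation}\label{eq:trim}
W_k(s)\le2W+\delta^{1/10}.
\end{equation}
Since $\lambda_kt_k\le C$, we may assume $W\ge\delta^{1/5}$.

\smallskip\noindent\textbf{Step 2: Concatenation.}
At a junction between members of $\mathcal B$, call the $2K$ surrounding steps its \emph{window}. Let $\eta$ be the weight of the pairs whose window is not good. Apply \eqref{eq:1dbridge} with $a=K$ to the two parts outside the window, and Lemma~\ref{lem:rough} to the window. This gives
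\[
\eta\le(CKs^2)^2\bigl[\p(\tau_{2K}^d>K^2d^2)+CK^2d^2/t_k\bigr]\le\delta^{1/2}\le W^2/4 .
\]
By \eqref{eq:rec}, the $q$-tuples from $\mathcal B$ with all windows good have weight at least $(W/2)^q$.

Each such concatenation is good. Indeed, a site visited on both sides of a junction lies within height $d$ of that junction. By cleanliness, it is visited only during the window.

\smallskip\noindent\textbf{Step 3: Multiplicity.}
A $d$-bridge factors uniquely into irreducible $d$-bridges, by cutting at every index $i$ with $Z_j^d\le Z_i^d\le Z_{j'}^d$ for all $j\le i\le j'$. These are the points of increase studied in \cite{Peres}. Let $\varrho$ be the weight of the irreducible bridges with at most $\bar I$ steps. By \eqref{eq:1dbridge},
\[
\sum_{j=1}^{s^3}\varrho^j\le C\log(s^3\bar I)\le Cs^2,\qquad\text{so}\qquad\varrho\le1-s^{-3}.
\]
A concatenation with $J$ irreducible factors comes from at most $\binom Jq\le(eJ/q)^q$ tuples. It has at most $q\bar I$ steps and lasts at least $q(s-1)t_k$. Separating $J\le s^6q$ from $J>s^6q$, we obtain
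\[
(W/2)^q\le(es^6)^q\,q\bar I\,P_k\bigl(q(s-1)t_k\bigr)+\sum_{J>s^6q}(eJ/q)^qe^{-J/s^3}.
\]
The last sum is at most $Cs^3e^{-qs^3/2}$. Take $q$-th roots and let $q\to\infty$:
\[
W\le2\max\bigl\{es^6e^{-\lambda_kt_k(s-1)},\,e^{-s^3/2}\bigr\}.
\]
Together with \eqref{eq:trim} and $\lambda_kt_k\le C$, this proves the proposition, and hence Theorem~\ref{thm:down}.\qed

\subsection{Proof of Corollary \ref{cor:lil}}

The claim is equivalent to $\liminf_tt_{L^*(t)}t^{-1}\log\log t=\lambda$. Given times $s_i$ and $\delta\in(0,1)$, define $k_i^\pm$ by
\[
t_{k_i^\pm}=\frac{\lambda s_i}{(1\pm\delta)\log\log s_i},\qquad\text{so that}\qquad P_{k_i^\pm}(s_i)=(\log s_i)^{-(1\pm\delta)+o(1)}.
\]
With $s_i=(1+\delta)^i$ and $k_i^+$, Borel--Cantelli and monotonicity show that the lower limit is at least $\lambda/(1+\delta)^2$.

Now take $s_i=i^{20i}$ and $k=k_i^-$. The events that $X[s_{i-1},s_i]$ is good are independent and have nonsummable probabilities, so infinitely many occur. Eventually $X[0,s_{i-1}]\subset B(\sqrt{s_{i-1}}\log s_i)$. Killing the walk at rate $1/s_i$ shows that, for every site $x$,
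\[
\p(L(s_i,x)>k)\le Ce^{-\pi k/(\log s_i+C)}\le C(\log s_i)^3/s_i .
\]
Thus some site of that ball exceeds $k$ with probability at most $C(\log s_i)^5s_{i-1}/s_i$, which is summable. Hence $L^*(s_i)\le k_i^-$ infinitely often. Let $\delta\downarrow0$.\qed

\section{Proof of Theorem \ref{thm:window}}\label{sec:window}

\subsection{Reduction to exit times}\label{sec:exit}

Put
\[
b:=\sqrt{\pi k},\qquad N:=\sqrt{t_k/2},\qquad n:=\log N,\qquad\text{so that}\quad b=2n-\log n+o(1).
\]
Let $D$ be a disc centred at $0$. From now on, $L(x)$ and $\ell(x)$ denote local times at the exit from $ND$. A site is \emph{thick} if $L(x)>k$.

\begin{proposition}\label{prop:exit}
There is $c_*\in(0,\infty)$, independent of $D$, with the following property. Let $U$ be open, with $\overline U\subset D$ and $\mu(\partial U)=0$ almost surely. For every bounded functional $\Phi$ that is almost surely continuous at $B$,
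\[
\e\bigl[\Phi(X^{(k)});\,NU\text{ contains no thick site}\bigr]\longrightarrow\e\bigl[\Phi(B)e^{-c_*\mu(U)}\bigr].
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:window} assuming Proposition \ref{prop:exit}]
Fix $s,\delta>0$, and let $\rho$ be the radius of $D$. For $i\in\z$, let $\Omega_i$ be the event that the rescaled path stays in $D/2$ up to time $s$ and is then at a height in $[i\delta,(i+1)\delta)$. Let $\Gamma_i$ be the event that it subsequently leaves $D$ before its height differs from $i\delta$ by $2\delta$. Set
\[
U_i:=\{v:|v|<\rho',\ |v_2-i\delta|>3\delta\},\qquad\rho/2<\rho'<\rho .
\]
Excluding countably many $\rho'$ and $\delta$, we have $\mu(\partial U_i)=0$ almost surely.

On $\Omega_i$, the conditional probability of $\Gamma_i$ given $B[0,s]$ is a continuous function $\gamma_i(B_s)$, bounded below. The corresponding probabilities for the walk converge uniformly to $\gamma_i$. On $\Omega_i\cap\Gamma_i$, no local time is added in $U_i$ between time $s$ and the exit.

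This has two consequences. First, the measures \eqref{eq:chaos} built from $B[0,s]$ converge vaguely in probability on $U_i$, on the event $\Omega_i$. The limits are consistent and define a measure $\mu^s$ off the horizontal line through $B_s$. We define $M_s$ to be its total mass. Second, Proposition~\ref{prop:exit}, applied to $\Phi\mathbf 1_{\Omega_i\cap\Gamma_i}/\gamma_i$, gives
\begin{equation}\label{eq:corridor}
\e\bigl[\Phi(X^{(k)});\,\Omega_i,\ \max_{NU_i}L(st_k,\cdot)\le k\bigr]\longrightarrow\e\bigl[\Phi(B)e^{-c_*\mu^s(U_i)};\,\Omega_i\bigr].
\end{equation}

The omitted sites lie within height $4\delta N$ of the endpoint. Time reversal turns them into sites within $4\delta N$ of the horizontal axis. The law of $\mu$ is rotation invariant and $\mu(\{0\})=0$, so $\mu$ almost surely does not charge that axis. By Proposition~\ref{prop:exit}, the omitted sites therefore have vanishing effect as $\delta\downarrow0$ and then $\rho\uparrow\infty$. Summing \eqref{eq:corridor} over $i$ proves the convergence.

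Replacing $|\log\eps|$ by $|\log\eps|+C$ in \eqref{eq:chaos} does not change the limit, by the last part of Proposition~\ref{prop:jego}. Brownian scaling then shows that $M_s$ has the law of $s^2M_1$.

Proposition~\ref{prop:exit} for small discs $U$ around $0$ gives $F(0+)=1$, so $M_1<\infty$. For $U$ close to $D$, it gives $F(s)<1$ for large $s$. Submultiplicativity then yields $F(s)\to0$, so $M_1>0$.
\end{proof}

\subsection{The one-point estimate and its preliminaries}

A quantity is \emph{negligible} if it is $O(n^{-a})$ for every $a$. We use the scales
\[
\nu:=n^{0.98},\quad\eps:=e^{-\nu},\quad w:=(\log n)^2,\quad r:=\eps N,\quad R:=re^w,\quad u:=n^{0.2},\quad\bar u:=n^{0.495}.
\]
Note that $r/R$ is negligible. Put $j_0:=\lfloor n^{0.4}\rfloor$, $j_1:=\lfloor\log r\rfloor$ and $\sigma:=\frac\pi2G_{B(R)}(0,0)$.

Order the sites by their local time $L$, breaking ties lexicographically. Write $\av_V$ for the average over $V$. We call $x$ a \emph{peak} if it is thick, is the largest site of $B(x,r)$ in this order, and satisfies
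\begin{equation}\label{eq:barrier}
\av_{B(x,e^j)}\pi\ell\le(b-2j+n^{0.01})^2\qquad\text{for all integers }j_0\le j\le j_1 .
\end{equation}

Let $m_x$ be the number of excursions into $B(x,R)$ that meet $B(x,r)$ before the exit from $ND$. For Brownian motion, let $m_v$ count the outward crossings of the annulus with centre $v$ and radii $\eps,\eps e^w$. To an integer $m$ we associate
\[
h:=\sqrt{2wm},\qquad z:=b-2\sigma-h=2\nu-h+O(w),\qquad\omega(m):=\sqrt\nu\,\eps^2\,\e e^{2H},
\]
where $H^2$ is a sum of $m$ independent exponential variables of mean $2w$. We write $h_x,z_x$ when $m=m_x$. Since $H/\sqrt w$ is the norm of a standard Gaussian vector in $\mathbb R^{2m}$,
\begin{equation}\label{eq:conc}
\p(|H-h|>a)\le Ce^{-ca^2/w},\qquad N^{-2}\omega(m)=r^{-2}e^{-2z+O(w)}.
\end{equation}
In particular, the event $|H-h|>n^{0.01}$ carries a negligible fraction of $\omega(m)$.

Under $\p_m$, take $m$ independent excursions from $\partial B(R)$ into $B(R)$, each with law proportional to $4^{-|\gamma|}$ on the excursions that meet $B(r)$. Give them $\mathrm{Exp}(1)$ holding times. Put $q(m):=\p_m(0\text{ is a peak})$.

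\begin{proposition}\label{prop:one}
There is $c_*\in(0,\infty)$ such that, uniformly in $m$,
\[
q(m)=(c_*+o(1))N^{-2}z\,\omega(m)\quad\text{if }u\le z\le\bar u,\qquad q(m)\le CN^{-2}u\,\omega(m)\quad\text{if }|z|\le u .
\]
\end{proposition}

This is proved in Section~\ref{sec:one}. We first record three lemmas. Sums over $x$ run over $N$ times a fixed compact subset of $D$, with $|x|>2R$. Integrals over $v$ run over the corresponding rescaled set.

Let $\mathcal G_x$ be generated by the path with its excursions into $B(x,R)$ before the exit erased, together with marks on those that meet $B(x,r)$. For Brownian motion, $\mathcal G_v$ is obtained by erasing the $m_v$ outward crossings and keeping their endpoints.

\begin{lemma}\label{lem:dec}
Given $\mathcal G_x$, if $m_x=m\le n^5$, the law of the path inside $B(x,r)$ has density $1+\text{negligible}$ with respect to its law under $\p_m$. Given $\mathcal G_v$, if $m_v=m\le n^5$, the same holds for the law of $H_v$ with respect to that of $H$.
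\end{lemma}

\begin{proof}
Translate $x$ to $0$. Let $p_y(a)$ be the probability, from $a$, of first entering $B(r)$ at $y$ before the next visit to $\partial B(R)$. Put $p(a):=\sum_yp_y(a)$. For $|a|=R/2+O(1)$, apply Lemma~\ref{lem:pot}(3) at $a$ and on $\partial B(R)$, and subtract. This gives $p_y(a)=\hm_{B(r)}(y)(p(a)+O(nr/R))$. Since $p(a)\ge c/w$, the relative error is negligible. The strong Markov property extends this to $a\in\partial B(R)$.

Given $\mathcal G_x$, the marked excursions are independent. Consider one with endpoints $a,a'$, and let $\gamma$ be its part from the first visit $y$ to the last visit $y'$ of $B(r)$. By reversibility, the law of $\gamma$ is proportional to $p_y(a)4^{-|\gamma|}p_{y'}(a')$. Up to a negligible relative error, it does not depend on $a,a'$. This proves the first claim.

A Brownian crossing contributes an exponential variable of mean $2w$ to $H_v^2$. After its last visit to the inner circle, the skew product makes its angle change by a Gaussian variable. The variance is the independent time taken by a three-dimensional Bessel process to reach $w$. The Fourier coefficients of this change are $jw/\sinh(jw)$. So the exit point is uniform up to a negligible relative error, whatever the local time.
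\end{proof}

\begin{lemma}\label{lem:law}
Let $\alpha:=\sqrt{\pi\ell(0)}$. For $m\le n^5$,
\begin{equation}\label{eq:crude}
\p_m(L(0)>k)\le C\p_m(\alpha>b)\le Cn^2N^{-2}\omega(m).
\end{equation}
For $|z|\le\bar u$, the density of $\alpha$ at $b+a$, with $|a|\le w$, is
\begin{equation}\label{eq:density}
(c_1+o(1))\,nN^{-2}\omega(m)e^{-2a},
\end{equation}
where $c_1>0$ is a constant. Also, $\p_m(\alpha>b+w)$ is a negligible multiple of $N^{-2}\omega(m)$.
\end{lemma}

\begin{proof}
An excursion hits $0$ with probability $p=\tilde w/\sigma$, where $\tilde w=w+O(1/r)$. It then adds an exponential variable of mean $2\sigma$ to $\alpha^2$. With $t:=\sigma-\tilde w$,
\[
\e_me^{-\theta\alpha^2}=\Bigl(\frac{1+2t\theta}{1+2\sigma\theta}\Bigr)^m .
\]
So $\alpha$ is a zero-dimensional Bessel process at time $t$, started from $H\sqrt{\tilde w/w}$. The factor $\sqrt{\tilde w/w}$ is harmless. The transition density from $H$ is
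\[
\frac Hte^{-(H^2+\alpha^2)/2t}I_1\Bigl(\frac{H\alpha}t\Bigr)\sim\sqrt{\frac H{2\pi t\alpha}}\;e^{2t-2(\alpha-H)}e^{-(\alpha-H-2t)^2/2t}\qquad(H\alpha/t\to\infty),
\]
and it is always bounded by a constant times the right side. We have $e^{2t-2b}\sim e^{2\kappa}n^2\eps^2N^{-2}$. In the stated range, $H\sim2\nu$ and the last exponential tends to $1$. With \eqref{eq:conc}, this gives \eqref{eq:density}.

The Bessel process is dominated by reflected Brownian motion, so $\e_me^{2\alpha}\le Ce^{2t}\e e^{2H}$. This gives both tail bounds for $\alpha$. Finally, given $\xi(0)>k$, we have $\ell(0)>k$ with probability bounded below.
\end{proof}

\begin{lemma}\label{lem:first}
With probability tending to one, every $x$ satisfies \eqref{eq:barrier} and $z_x\ge-u$. Moreover,
\[
N^{-2}\sum_x\e\,\omega(m_x)\le C,\qquad N^{-2}\sum_x\e[\omega(m_x);|z_x|\le u]\le Cu/\sqrt\nu ,
\]
and $N^{-2}\sum_x\e[\omega(m_x);z_x>\bar u]$ is negligible. The claims about $z$ and $\omega$ also hold for Brownian motion, with $\int dv$ in place of $N^{-2}\sum_x$.
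\end{lemma}

\begin{proof}
From any starting point, the average of $\pi\ell$ over a disc of radius $e^j(1+n^{-3})$ has mean at most $M:=2(n-j)+C$. By Kac's moment formula, its $i$-th moment is at most $i!M^i$. Hence it exceeds $1-Cn^{-3}$ times the bound in \eqref{eq:barrier} with probability at most $Cne^{-2(n-j)-n^{0.01}}$. A union bound over $j$ and a net of mesh $e^jn^{-3}$ proves \eqref{eq:barrier}.

By Lemma~\ref{lem:pot}(2), with $\nu':=\nu+C$ and $m\ge1$,
\[
\p(m_x\ge m)\le\Bigl(1-\frac w{\nu'}\Bigr)^{m-1},\qquad
\p(m_x=m)\le\frac{C\log(CN/|x|)}\nu\cdot\frac w{\nu'}\Bigl(1-\frac w{\nu'}\Bigr)^{m-1}.
\]
When $z<-u$, the first bound is at most $C\eps^2e^{-u}$. It remains valid when both radii move by $rn^{-5}$ so as to narrow the annulus. A net of that mesh proves $z_x\ge-u$ for all $x$.

If $m$ has the geometric law in the second bound, then $H^2$ is exponential with mean $2\nu'$. Therefore the contribution of $H\in dH$ to $N^{-2}\sum_x\e\,\omega(m_x)$ is at most
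\[
C\nu^{-1/2}(H/\nu)\,e^{-(H-2\nu')^2/2\nu'}\,dH .
\]
The term $m=0$ is negligible. The three estimates now follow from \eqref{eq:conc}. The Brownian proof is the same.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exit} assuming Proposition \ref{prop:one}}

Define
\[
I_x:=\mathbf 1\{x\text{ is a peak},\,u\le z_x\le\bar u\},\qquad\Lambda_x:=q(m_x)\mathbf 1\{u\le z_x\le\bar u\}.
\]
Let $\mathcal N$ and $\Lambda$ be their sums over $NU$.

\smallskip\noindent\textbf{Step 1: Reduction to $\mathcal N$.}
The local time at any site is dominated by an exponential or geometric variable of mean $\frac2\pi(n+C)$. Thus
\begin{equation}\label{eq:single}
\p(L(x)>k)\le Cn^2N^{-2}.
\end{equation}
With probability tending to one, there are at most $n^3$ thick sites, and none lies in $B(2R)$. From a thick site, move repeatedly to the largest site within distance $r$. By Lemma~\ref{lem:first}, this reaches a peak within distance $n^3r=o(N)$.

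By Proposition~\ref{prop:one} and Lemmas~\ref{lem:dec}--\ref{lem:first}, the expected number of peaks with $|z_x|\le u$ or $z_x>\bar u$ is $O(u^2/\sqrt\nu)=o(1)$. Since $\mu(\partial U)=0$, comparison with slightly larger sets shows that it suffices to treat the event $\{\mathcal N=0\}$.

\smallskip\noindent\textbf{Step 2: Peaks are isolated.}
Write $x\approx y$ if $|x-y|\le3R$. By \eqref{eq:conc} and \eqref{eq:crude},
\begin{equation}\label{eq:local}
\sum_{y\approx x}\Lambda_y\le e^{-u}.
\end{equation}
We claim that $\sum_{x\approx y,\,x\ne y}\e[I_xI_y]$ is negligible. Distinct peaks are more than $r$ apart. Let $m_y'$ be the excursion count around $y$ for the radii $re^{-w}/2$ and $r/2$, and put $h_y':=\sqrt{2wm_y'}$. Apply Lemma~\ref{lem:dec} and \eqref{eq:crude} with these radii. Given the exterior of this smaller disc, $y$ is thick with probability at most
\begin{equation}\label{eq:primed}
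r^{-2}\exp\{-2(b-2\sigma-h_y')+O(w)\}.
\end{equation}
This applies when $m_y'\le n^5$, which fails with probability $O(N^{-10})$.

The exterior determines $L(x)$. So \eqref{eq:single} and \eqref{eq:primed} show that pairs with $b-2\sigma-h_y'\ge u/2$ contribute at most $e^{-u+O(w)}$.

For the other pairs, $h_y'-h_y>u/2$. By Lemma~\ref{lem:pot}(2), under $\p_m$ the count $m'$ is a sum of $m$ independent variables with mean $1+O(e^w/r)$ and uniform exponential tails. Bernstein's inequality gives $\p_m(h'-h>a)\le Ce^{-ca^2/w}$. With \eqref{eq:conc}, \eqref{eq:primed} and Lemma~\ref{lem:first}, the expected number of such $y$ is at most $e^{-cu^2/w+O(w)}$. Each has at most $Ce^{2w}$ peaks $x\approx y$. This proves the claim.

\smallskip\noindent\textbf{Step 3: Poisson approximation.}
We use an interpolation in the spirit of the Chen--Stein method \cite{Chen}. Let $\Phi=\Phi(X^{(k)})$ be bounded and Lipschitz for the usual metric of locally uniform convergence. For $t\in[0,1]$, put
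\[
Q(t):=\e\bigl[\Phi\,(1-t)^{\mathcal N}e^{-(1-t)\Lambda}\bigr].
\]
Then
\[
Q'(t)=\sum_x\e\Bigl[\Phi\,e^{-(1-t)\Lambda}\bigl(\Lambda_x(1-t)^{\mathcal N}-I_x(1-t)^{\mathcal N-I_x}\bigr)\Bigr].
\]
In the term indexed by $x$, delete all $y\approx x$ from the sums in the exponents. The total error is negligible, by Step 2 and $\e[\mathcal N+\Lambda]\le Cn^2$.

Also evaluate $\Phi$ on the path with its excursions into $B(x,R)$ erased. Outside an event of probability $O(N^{-10})$, the erased time is at most $R^2n^{10}$, and up to time $n^2t_k$ the walk moves at most $Rn^6$ in any interval of that length. So this error is negligible too.

The term is now the expectation of $\Lambda_x-I_x$ times a bounded $\mathcal G_x$-measurable variable. By Lemma~\ref{lem:dec}, the sum of these terms is negligible. Hence $Q(1)-Q(0)\to0$, that is,
\begin{equation}\label{eq:poisson}
\e[\Phi;\mathcal N=0]-\e[\Phi e^{-\Lambda}]\longrightarrow0 .
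\end{equation}

\smallskip\noindent\textbf{Step 4: Identification of $\Lambda$.}
For Brownian motion, put
\[
\zeta_v:=g(H_v)\mathbf 1\{u\le z_v\le\bar u,\ |H_v-h_v|\le n^{0.01}\}\ge0 .
\]
Lemmas~\ref{lem:dec} and \ref{lem:first}, with \eqref{eq:conc}, show that $\int|g(H_v)-\zeta_v|\,dv\to0$ in probability. The omitted disc $|v|\le2\eps e^w$ contributes negligibly to $\mu_\eps$ in mean, since $H_v^2$ is dominated by an exponential variable of mean $2\nu'$.

Let $\bar\zeta_v$ be the expectation of the formula for $\zeta_v$, with $m=m_v$ fixed and $H$ in place of $H_v$. Then
\[
\bar\zeta_v=(1+o(1))z_v\,\omega(m_v)\mathbf 1\{u\le z_v\le\bar u\}.
\]
For a continuous function $\varphi$ with compact support in $D$, put $T:=\int\varphi(v)(\zeta_v-\bar\zeta_v)\,dv$. Let $T_v$ be the same integral without the disc of radius $3\eps e^w$ around $v$. It is $\mathcal G_v$-measurable, and $|T-T_v|\le Ce^{-u}$. Replacing $T$ by $T_v$ inside $\tanh$ and using Lemma~\ref{lem:dec}, we get
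\[
\e[T\tanh T]=\int\varphi(v)\,\e[(\zeta_v-\bar\zeta_v)\tanh T]\,dv\longrightarrow0 .
\]
By Proposition~\ref{prop:jego}, the positive measures $\bar\zeta_v\,dv$ converge vaguely to $\mu$ in probability.

Finally, use the Koml\'os--Major--Tusn\'ady coupling \cite[Chapter 7]{LL}. It gives $|X^{(k)}_s-B_s|\le N^{-1/3}$ for $s\le n^2$, with both exits occurring before that time, outside probability $N^{-c}$. The counts $m_{\lfloor Nv\rfloor}$ and $m_v$ can then differ only through a near miss. This means that $B$ comes within $3N^{-1/3}$ of the circle it must next cross, or of $\partial D$, and then moves a distance $\eps/2$ before crossing it by that margin. Each of the at most $n^5$ crossings has probability $N^{-1/3+o(1)}$ of a near miss. So the counts agree outside probability $N^{-c}$, for each $v$.

Our integrands are at most $e^{C\nu}=N^{o(1)}$. Proposition~\ref{prop:one} therefore gives $\Lambda-c_*\mu(U)\to0$ in probability. With \eqref{eq:poisson}, this proves the proposition for Lipschitz $\Phi$. The general case follows from the portmanteau theorem.\qed

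\subsection{Proof of Proposition \ref{prop:one}}\label{sec:one}

\subsubsection{Main idea}

Given the local time at $0$, Lemma~\ref{lem:iso} compares the surrounding local times with a free field pinned at $0$. Its circle averages form a Gaussian bridge. For $0$ to be a peak, this bridge must essentially stay positive, which has probability of order $z/n$. The constant in front is decided near $0$, where the comparison is accurate. We construct that constant first.

\subsubsection{A ballot constant for the pinned field}

Let $\phi^0$ be the centred Gaussian field with covariance $A(y)+A(y')-A(y-y')$, and put $\Psi:=\phi^0-2A$. In continuous time, set $\widetilde\Psi:=\Psi$. In discrete time, take independent standard Gaussian variables $\chi_e$ on the edges and set
\[
\widetilde\Psi(y):=\frac12\Psi(y)+\frac18\sum_{y'\sim y}\Psi(y')+\sqrt{\frac\pi{32}}\sum_{e\ni y}\chi_e .
\]
Put $\Theta:=\widetilde\Psi(0)$. For $j\ge1$, let $\mathcal F_j$ be generated by the $\chi_e$ and by $\phi^0$ on $B(e^j)$. Define
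\[
W_j:=-\sum_y\hm_{B(e^j)}(y)\phi^0(y),\qquad E_j^\eta:=\{\widetilde\Psi(y)\le\Theta+\eta\text{ for }0<|y|\le e^j-1\}.
\]
By Lemma~\ref{lem:pot}(4), $\mathrm{Cov}(\phi^0(y),W_j)=-A(y)$ on $B(e^j)$. Hence $W_{j+1}-W_j$ is independent of $\mathcal F_j$. Also $\sigma_j:=\Var W_j=j+O(1)$, and $\phi^0+W_j$ has covariance $\sigma_j-A(y-y')$ on $B(e^j)$.

\begin{lemma}\label{lem:ballot}
We have $\e[e^{2\Theta};E_j^1]\le Cj^{-0.4}$. The limit
\[
V(\eta):=\lim_{j\to\infty}\e[e^{2\Theta}W_j^+;E_j^\eta]
\]
exists for $|\eta|\le1$, is continuous at $0$, and satisfies $0<V(0)<\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal A_j:=\{e^{j-1}-1<|y|\le e^j-1\}$ and $\Delta_j:=\max_{\mathcal A_j}\widetilde\Psi-\Theta+W_j$. We first show that, for every $p$,
\begin{equation}\label{eq:deco}
\p(|\Delta_j|>a)\le C_pa^{-p}\qquad\text{for }a\ge j^{0.1}.
\end{equation}
For $y\in\mathcal A_j$, we have $\e e^{2(\Psi(y)+W_j)}\le Ce^{-2j}$, and the same holds for $\widetilde\Psi$. This gives the upper tail.

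For the lower tail, a single site suffices when $a\ge j^2$. So we need only treat $a=j^{0.1}$, with an error smaller than every power of $j$. Put $a':=a/10$. On a square of side $ce^j$ in $\mathcal A_j$, write $\phi^0$ as a free field $\phi'$ plus an independent harmonic function $\phi''$. By Lemma~\ref{lem:max}, the maximizer $y$ of $\phi'$ has $\phi'(y)\ge2j-a'$. A union bound shows that it is a site with $\Var\phi'(y)\ge j-2a'$, except with probability $Ce^{-2a'}$. Given $\phi'$, the variable $\phi''(y)+W_j$ is then centred with variance at most $3a'$. Thus $\Psi(y)+W_j\ge-3a'$, except with probability $Ce^{-ca'}$.

At each fixed site, $\widetilde\Psi-\Psi$ has bounded mean, variance, and covariance with $\Psi+W_j$. Tilting by $e^{2(\Psi(y)+W_j)}$ gives
\[
\sum_{y\in\mathcal A_j}\p\bigl(\Psi(y)+W_j\ge-3a',\ \widetilde\Psi(y)-\Psi(y)<-a'\bigr)\le Ce^{6a'-ca'^2}.
\]
This proves \eqref{eq:deco}.

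Let $\hat\p$ be the law tilted by $e^{2\Theta}$. Under it, \eqref{eq:deco} still holds, and the increments of $W$ are unchanged. On $E_j^\eta$, we have $W_i\ge\Delta_i-\eta$ for all $i\le j$. So the ballot estimate and \eqref{eq:deco} give
\begin{equation}\label{eq:survive}
\hat\p(E_j^\eta)\le C(|\eta|+j^{0.1})/\sqrt j .
\end{equation}
By the martingale property,
\[
\hat\e[W_{j-1};E_{j-1}^\eta]-\hat\e[W_j;E_j^\eta]=\hat\e[W_j;E_{j-1}^\eta\setminus E_j^\eta].
\]
On the last event, $W_{j-1}\ge\Delta_{j-1}-\eta$ and $W_j<\Delta_j-\eta$. For $|\eta|\le1$, the right side is therefore $O(j^{0.1}\hat\p(E_{j-1}^\eta\setminus E_j^\eta)+j^{-2})$. By \eqref{eq:survive} and summation by parts, these terms are summable, uniformly in $\eta$. Also $\hat\e[W_j^-;E_j^\eta]=O(j^{-0.3})$. Thus $V$ exists as a uniform limit of continuous functions.

For positivity, take $\eta$ large and let $\tau$ be the first $j$ for which $E_j^\eta$ fails. Then $W_\tau+\eta<\Delta_\tau$. By \eqref{eq:deco} and \eqref{eq:survive}, $\hat\e\Delta_\tau^+\le C+\hat\e\tau^{0.1}\le C\eta^{0.2}$. With $E:=\{\sum_{y\sim0}\phi^0(y)\ge0\}\in\mathcal F_1$, optional stopping gives, for all $j$,
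\[
\hat\e[W_j+\eta;E\cap E_j^\eta]\ge\hat\e[W_1+\eta;E]-C\eta^{0.2}\ge1 .
\]
Now subtract $3\eta$ from $\phi^0$ at every site other than $0$. This maps $E_j^\eta$ into $E_j^0$, increases $W_j$ by $3\eta$, and changes $\Theta$ by a constant. The Cameron--Martin factor is $\exp\{c\eta\sum_{y\sim0}\phi^0(y)-c'\eta^2\}$, which is bounded below on $E$. Hence $V(0)>0$.
\end{proof}

\subsubsection{Completion of the proof}

Assume $|z|\le\bar u$. We may restrict to
\begin{equation}\label{eq:range}
b-(\log n)^{2/3}\le\alpha\le b+w .
\end{equation}
For the upper limit, this follows from Lemma~\ref{lem:law}. The lower limit matters only in discrete time. Given $\xi(0)>k$, it fails with probability at most $e^{-c(\log n)^{4/3}}$, and we use \eqref{eq:crude}. From now on we condition on $\alpha$.

\smallskip\noindent\textbf{Step 1: Passing to a Poisson process.}
Suppose that $J$ of the $m$ excursions hit $0$. Cutting at the visits to $0$ gives three independent families:
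\begin{itemize}
\item a Poisson process of loops at $0$, with intensity $\pi^{-1}\alpha^24^{-|\gamma|}$;
\item $2J$ independent crossings between $0$ and $\partial B(R)$;
\item $m-J$ independent side excursions, which meet $B(r)$ but not $0$.
\end{itemize}
Put $\hat\alpha:=\alpha$ in continuous time. In discrete time, let $\hat\alpha^2/\pi$ be the number of loops. For a fixed small $\eta>0$, let $\mathcal E^\pm$ be the event that \eqref{eq:barrier} holds at $0$, and that
\[
\hat\alpha\pm\eta>b,\qquad\sqrt{\pi L(y)}\le\hat\alpha\pm\eta\quad\text{for }0<|y|\le r .
\]
Both events are decreasing in the crossings and side excursions. The event $\mathcal E^-$ implies that $0$ is a peak. Conversely, if $0$ is a peak and $J=o(n)$, then $\mathcal E^+$ holds.

Let $\q^\pm$ be the law of the process \eqref{eq:intensity} on $V=B(R)\setminus\{0\}$, with $f(0)=\alpha$ and $f=h':=h\mp n^{0.01}$ on $\partial B(R)$. Keep $\ell(0)=\alpha^2/\pi$. We claim that, up to negligible additive errors,
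\begin{equation}\label{eq:sandwich}
(1-o(1))\q^-(\mathcal E^-)\le\p_m(0\text{ is a peak}\mid\alpha)\le(1+o(1))\q^+(\mathcal E^+).
\end{equation}
Under $\q^\pm$, the loops have the same law as above. The number of crossings is Poisson with mean $\vartheta:=\alpha h'/\sigma\asymp\nu$. With $p$ as in the proof of Lemma~\ref{lem:law}, the conditional probabilities $p_J$ of $J$ satisfy
\[
\frac{p_{J+1}}{p_J}=\frac{(m-J)p\,\alpha^2}{2\sigma(1-p)J(J+1)}
=\frac{\vartheta^2\bigl(1+O(n^{-0.97})\bigr)}{(2J+1)(2J+2)}\qquad\text{for }|2J-\vartheta|\le\sqrt n .
\]
The exact ratios decrease in $J$, so this window carries all but negligible mass. Within it, $p_J$ is $2+o(1)$ times the Poisson probability of $2J$. Consecutive Poisson probabilities there have ratio $1+o(1)$, so monotonicity removes the parity restriction.

The number of side excursions under $\q^\pm$ is Poisson with mean $h'^2(1-p)/(2\tilde w)$. Except with negligible probability, it is below $m-J$ under $\q^+$ and above $m-J$ under $\q^-$. This proves \eqref{eq:sandwich}.

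\smallskip\noindent\textbf{Step 2: Passing to the pinned field.}
Apply Lemma~\ref{lem:iso} under $\q^\pm$. Define $W_*$ and $\sigma_*$ like $W_j$ and $\sigma_j$, using the set $B(R)\cup\partial B(R)$. Then $\sigma_*=\sigma+O(1/R)$. Put $z':=\alpha-h'-2\sigma=z+O(n^{0.01})$.

The field $\phi^0$ is the sum of a free field on $V$ and an independent harmonic part. By Lemma~\ref{lem:pot}(1), the harmonic part has covariance $A(y)A(y')/\sigma+O(r/R)$ on $B(10r)$. Given $W_*$, its mean is $-W_*A/\sigma_*$ and its variance is $O(r/R)$. On the same disc, $f=\alpha-(2+z'/\sigma)A+O(r/R)$. We can therefore couple the fields so that
\[
\psi=\alpha+\Psi+\text{negligible}\quad\text{on }B(10r),\qquad\text{with $\Psi$ conditioned on }W_*=z'.
\]
This and the other pathwise statements in Steps 2 and 3 hold outside events of negligible probability. The conditioning has density at most $C\sqrt n$ on $\mathcal F_{j_1+2}$, so it preserves such events.

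On $B(e^{j_0})$, both $|\Psi|$ and $|\phi|$ are at most $Cn^{0.4}$. In continuous time, $\psi^2=\pi\ell+\phi^2$ gives
\begin{equation}\label{eq:inner}
\sqrt{\pi L(y)}=\alpha+\widetilde\Psi(y)+o(1)\quad\text{for }0<|y|\le e^{j_0}-1,\qquad\hat\alpha=\alpha+\Theta+o(1).
\end{equation}

The same holds in discrete time. Given $\psi$ and the parities of the $K_e$, these counts are independent Poisson variables conditioned on parity. By unimodality, that conditioning moves the relevant quantiles by $O(1)$. The quantile coupling thus provides independent standard Gaussians $\chi_e$, independent of $\Psi$, with
\[
K_e=\kappa_e+\sqrt{\kappa_e}\,\chi_e+O(1+\chi_e^2),\qquad\kappa_e:=\frac{\psi(y)\psi(y')}{2\pi},
\]
on this disc. The number of visits of $\mathcal P\cup\mathcal L$ to $y$ is $\frac12\sum_{e\ni y}K_e=\pi^{-1}(\alpha^2+2\alpha\widetilde\Psi(y))+O(n^{0.9})$. Since $\phi^2\le Cn^{0.8}$, at most $n^{0.9}$ of these visits belong to $\mathcal L$. At $0$, the crossings account for $O(\nu)=o(n)$ visits. This gives \eqref{eq:inner}.

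\smallskip\noindent\textbf{Step 3: The outer scales.}
Embed $(W_j)$ and $W_*$ in a Brownian motion at the times $\sigma_j$ and $\sigma_*$. Let $\underline W$ be its minimum on $[\sigma_{j_0},\sigma_*]$. Its oscillation on intervals of length $O(w)$ is at most $n^{0.01}$, and its absolute value is at most $n^{0.6}$. For averages over $B(e^j)$ with $j_0\le j\le j_1$,
\[
\av\psi=\alpha-2j-W_j+O(n^{0.01}),\qquad\av\psi^2-(\av\psi)^2\le n^{1.01},\qquad\av\phi^2\le n^{1.01}.
\]
Indeed, the first error is Gaussian with bounded mean and variance. The other two quantities are averages of squares of Gaussian variables with second moments $O(n)$, apart from a deterministic part of bounded mean square.

Since $b-2j\ge\nu$, it follows that $\sqrt{\av\pi\ell}=\alpha-2j-W_j+O(n^{0.03})$. So \eqref{eq:barrier} implies $\underline W\ge-n^{0.1}$, and is implied by $\underline W\ge n^{0.1}$.

Suppose that $\underline W\ge n^{0.1}$. The union bound in Lemma~\ref{lem:ballot} gives $\max_{\mathcal A_j}\Psi\le-W_j+n^{0.01}$ for $j_0<j\le j_1+2$. Another union bound gives $\psi\ge-2\sigma-n^{0.01}\ge-(\alpha-\nu)$. Hence $\sqrt{\pi\ell}\le|\psi|\le\alpha-n^{0.1}/2$ for $e^{j_0}-1<|y|\le r$. At the site of this region that maximizes $\xi$, the holding times give $\sqrt{\pi\xi}\le\sqrt{\pi\ell}+\log n$. So $\sqrt{\pi L}\le\hat\alpha-\eta$ throughout the region, for both walks.

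Combining this with \eqref{eq:inner}, and putting
\[
\mathcal I^\pm:=E_{j_0}^{\pm2\eta}\cap\{\alpha+\Theta\pm2\eta>b\},
\]
we obtain
\[
\mathcal E^+\subset\mathcal I^+\cap\{\underline W\ge-n^{0.1}\},\qquad
\mathcal E^-\supset\mathcal I^-\cap\{\underline W\ge n^{0.1}\}.
\]

\smallskip\noindent\textbf{Step 4: The ballot computation.}
Given $\mathcal F_{j_0}$ and $W_*=z'$, the reflection principle shows that $\underline W\ge a$ has probability
\[
1-\exp\Bigl\{-\frac{2(W_{j_0}-a)^+(z'-a)^+}{\sigma_*-\sigma_{j_0}}\Bigr\}.
\]
We may restrict to $|W_{j_0}|\le n^{0.21}$. There the exponent is $o(1)$ for $a=\pm n^{0.1}$, and the conditioning has density $1+o(1)$ on $\mathcal F_{j_0}$. Up to negligible errors, $\q^+(\mathcal E^+)$ is therefore bounded above, and $\q^-(\mathcal E^-)$ below, by
\[
\frac{2+o(1)}n\,(z\pm2n^{0.1})^+\;\e\bigl[(W_{j_0}\pm n^{0.1})^+;\mathcal I^\pm\bigr].
\]
Integrate over \eqref{eq:range} against \eqref{eq:density}, using \eqref{eq:sandwich} and
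\[
\int e^{-2(\alpha-b)}\mathbf 1\{\alpha+\Theta\pm2\eta>b\}\,d\alpha=\tfrac12e^{2\Theta\pm4\eta}.
\]
The truncation of this integral has negligible effect, since $\Theta$ is Gaussian. By Lemma~\ref{lem:ballot}, the shifts $\pm n^{0.1}$ of $W_{j_0}$ change the expectation by $O(n^{0.1}j_0^{-0.4})=o(1)$. Thus, up to a negligible error, $N^2q(m)/\omega(m)$ lies between the two quantities
\[
\bigl(c_1e^{\pm4\eta}V(\pm2\eta)+o(1)\bigr)(z\pm2n^{0.1})^+ .
\]
Since $n^{0.1}=o(u)$, letting $\eta\downarrow0$ proves Proposition~\ref{prop:one} with $c_*=c_1V(0)$.\qed

\begin{thebibliography}{99}\small
\bibitem{ALS} J. Aru, T. Lupu and A. Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BL} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).
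\bibitem{BLtree} M. Biskup and O. Louidor. A limit law for the most favorite point of simple random walk on a regular tree. \emph{Ann. Probab.} 52 (2024).
\bibitem{BZ} M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{Chen} L. H. Y. Chen. Poisson approximation for dependent trials. \emph{Ann. Probab.} 3 (1975).
\bibitem{CP} O. Collin and S. Popov. Deviation probabilities for global events in two dimensions (I): independent excursions. arXiv:2610.26640.
\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Thick points for planar Brownian motion and the Erd\H os--Taylor conjecture on random walk. \emph{Acta Math.} 186 (2001).
\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni. Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.
\bibitem{Ding} J. Ding. Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
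\bibitem{EKMRS} N. Eisenbaum, H. Kaspi, M. B. Marcus, J. Rosen and Z. Shi. A Ray--Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28 (2000).
\bibitem{ET} P. Erd\H os and S. J. Taylor. Some problems concerning the structure of random walk paths. \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960).
\bibitem{HW} J. M. Hammersley and D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math.} 13 (1962).
\bibitem{HHK} R. van der Hofstad, F. den Hollander and W. K\"onig. Weak interaction limits for one-dimensional random polymers. \emph{Probab. Theory Related Fields} 125 (2003).
\bibitem{Jego} A. Jego. Critical Brownian multiplicative chaos. \emph{Probab. Theory Related Fields} 180 (2021); arXiv:2005.14610.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
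\bibitem{LeJan} Y. Le Jan. \emph{Markov Paths, Loops and Fields}. Lecture Notes in Math. 2026, Springer, 2011.
\bibitem{LZ} X. Li and Y. Zheng. Large deviations for maximum local time of simple random walk in dimensions $d\ge3$. arXiv:2604.10214.
\bibitem{LZ2} X. Li and Y. Zheng. Loop pruning and downward deviations for maximum local time of discrete-time simple random walks. arXiv:2605.16086.
\bibitem{LS} O. Louidor and S. Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.
\bibitem{Peres} Y. Peres. Points of increase for random walks. \emph{Israel J. Math.} 95 (1996).
\bibitem{PV} S. Popov and Q. Vogel. On large deviations for the range of a two-dimensional random walk. arXiv:2602.21809.
\bibitem{Rosen} J. Rosen. Tightness for thick points in two dimensions. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Werner} W. Werner. On the spatial Markov property of soups of unoriented and oriented loops. \emph{S\'eminaire de Probabilit\'es XLVIII}, Springer, 2016.
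\bibitem{Zhou} Y. Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
\end{thebibliography}

\end{document}
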